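# Non-uniqueness for the non-abelian light ray transform and for Lorentzian scattering data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the inverse problem of recovering a time-dependent connection from its parallel transport along null geodesics. For compactly supported abelian connections on Minkowski space, the solution is known to be unique up to gauge. We show that uniqueness fails for every compact semisimple structure group, on every Lorentzian manifold of dimension at least three. Any smooth connection can be hidden by modifying it in an arbitrarily thin shell. We also determine the range of the transform, which is constrained only by support and homotopy. The same construction produces smooth metrics that equal the Minkowski metric outside a compact set and have its null scattering data, but are not conformally flat.

## 1. Introduction

### 1.1. Setting

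Let $(M,g)$ be a smooth time-oriented Lorentzian manifold of dimension $1+d$, with $d\ge2$. Let $G\subset \mathrm U(n)$ be a compact connected Lie group whose Lie algebra $\mathfrak g\neq0$ is semisimple. The main example is $\mathrm{SU}(n)$ with $n\geq 2$. By a connection we mean a smooth $\mathfrak g$-valued one-form $A$ on $M$. Its parallel transport along a curve $\gamma:[0,\tau]\to M$ is $P^A_\gamma=U(\tau)$, where
$$\dot U+A(\dot\gamma)U=0,\qquad U(0)=I. \tag{1.1}$$
The *non-abelian light ray transform* of $A$ records $P^A_\gamma$ for the null geodesics $\gamma$ that cross a given region. It is unchanged when $A$ is replaced by $\varphi^{-1}d\varphi+\varphi^{-1}A\varphi$, with $\varphi:M\to G$ equal to $I$ outside the region. The injectivity problem asks whether this gauge is the only ambiguity.

If $M=\mathbb R\times M_0$ is a product and $A$ is pulled back from $M_0$, we obtain the non-abelian X-ray transform on $M_0$. St-Amant [StA24] recovers it with Gaussian beams from a Dirichlet-to-Neumann map at high fixed frequency. It is injective up to gauge for compactly supported connections on Euclidean space [Nov02, Esk04], on simple surfaces [PS20], and, in dimension at least three, on manifolds with strictly convex boundary that carry a strictly convex function [PSUZ19].

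For a time-dependent connection, Gaussian beams for the wave equation give the light ray transform instead. In the abelian case on Minkowski space, the data determine the Fourier transform of the curvature at spacelike covectors. Compact support then gives uniqueness by analytic continuation [Ste89, Sal13]. Abelian results for analytic and for stationary metrics can be found in [Ste17, FIO21].

The non-abelian case has remained open, even for compactly supported connections on Minkowski space. The recent paper [Nat26] reports no known results on it, apart from an assertion of non-invertibility without proof. Two methods avoid the question. The first uses a nonlinearity to produce parallel transport along *broken* rays, which does determine the connection [CLOP22, CLOP21, StA22]. Its elliptic counterpart is developed in [StA24]. The second uses unique continuation for the wave equation [AFO22, GO25].

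### 1.2. Connections

We show that the unbroken transform is never injective. In fact, it places no restriction on the connection in a compact set.

**Theorem 1.1.** *Let $(M,g)$ be globally hyperbolic, let $\Omega\subset M$ be open, and let $K\subset\Omega$ be compact. Given any two connections $A_0$ and $A_1$, there is a smooth connection $A_2$ such that*

1. *$A_2=A_0$ near $K$;*
2. *$A_2=A_1$ outside a compact subset of $\Omega$;*
3. *$P^{A_2}_\gamma=P^{A_1}_\gamma$ for every null geodesic segment $\gamma$ with endpoints outside $\Omega$.*

Every point of a Lorentzian manifold has a globally hyperbolic neighbourhood, so the conclusion holds on any $(M,g)$ when $\Omega$ is small. Choosing $A_0$ so that the norm of a curvature component differs from that of $A_1$ at a point of $K$, we get connections $A_1$ and $A_2$ that are not gauge equivalent. On Minkowski space the examples can be taken small and of a special form.

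**Corollary 1.2.** *Let $\Omega\subset\mathbb R^{1+d}$ be nonempty and open, and let $k\in\mathbb N$. There are nonzero $\Phi\in C_c^\infty(\Omega;\mathfrak g)$ of arbitrarily small $C^k$ norm such that $\Phi\,dt$ has trivial parallel transport along every light ray of Minkowski space. These connections are not flat.*

We can also describe the range. For globally hyperbolic $(M,g)$, let $\mathcal R$ be the manifold of inextendible, unparametrised, future-directed null geodesics. A compactly supported connection defines a smooth map $P^A:\mathcal R\to G$. For $V\subset M$ open, let $\mathcal R_V$ be the set of rays that meet $V$. Let $\mathcal G_V$ be the group of smooth maps $\mathcal R\to G$ that are joined to $I$ by a smooth homotopy equal to $I$ outside a compact subset of $\mathcal R_V$.

**Theorem 1.3.** *Let $(M,g)$ be globally hyperbolic, let $V\subset M$ be open, and let $A$ be a compactly supported connection. Then*
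$$\{P^{A+a}: a\in C_c^\infty(V;T^*M\otimes\mathfrak g)\}=\{P^AQ: Q\in\mathcal G_V\}.$$

Note that $\dim\mathcal R=2d-1$ is larger than $\dim M$ when $d\geq3$. The problem is then formally overdetermined, and yet the data satisfy no compatibility equation.

### 1.3. Metrics

The corresponding problem for metrics is Lorentzian scattering rigidity, formulated in [Ste24]. It asks whether the entry and exit data of null geodesics determine a metric up to diffeomorphisms and conformal changes. Its linearisation is an abelian light ray transform, and [Ste24] proves generic local rigidity among stationary metrics. For time-independent wave speeds, Euclidean space is rigid [Cro91]. Minkowski space is also rigid when the data are solutions of the wave equation [ORS24].

We work on $\mathbb R\times\mathbb R^d$ with
$$g=-dt^2+h_t, \tag{1.2}$$
where $h_t$ is a smooth family of Riemannian metrics, Euclidean outside a compact subset of $\mathbb R^{1+d}$. In Gaussian normal coordinates, every Lorentzian metric is locally of this form.

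**Theorem 1.4.** *Let $g$ be as in (1.2), let $\Omega$ be open, and let $K\subset\Omega$ be compact. Let $g_0$ be equal to $g$ outside $K$ and sufficiently close to $g$ in $C^\infty$. Then there is a smooth metric $g_1$ such that*

1. *$g_1=g_0$ on $K$;*
2. *$g_1=-dt^2+c^{-2}h_t$ outside $K$, where $c=1$ outside a compact subset of $\Omega$;*
3. *there is a bijection between the inextendible null geodesics of $g$ and those of $g_1$, under which corresponding geodesics coincide outside $\Omega$.*

*Moreover, for each $k$, the metric $g_1$ is as close to $g$ in $C^k$ as we wish if $g_0$ is close enough to $g$ in $C^\infty$.*

**Corollary 1.5.** *Minkowski space is not scattering rigid. For every nonempty open set $\Omega$ and every $k$, there is a smooth speed $c$, with $c-1$ compactly supported in $\Omega$ and arbitrarily small in $C^k$, such that $-dt^2+c^{-2}|dx|^2$ is not conformally flat and has the null scattering data of Minkowski space.*

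Theorem 1.4 is perturbative, whereas Theorems 1.1 and 1.3 are not. All these results concern rays. We do not claim that the Dirichlet-to-Neumann maps of the corresponding wave equations agree.

Let us explain the mechanism. Consider a *grating*
$$(\alpha\cos N\phi+\beta\sin N\phi)\,dt,$$
where $\alpha,\beta$ are $\mathfrak g$-valued, $N$ is large and $d\phi$ is timelike. The phase is not stationary along any light ray, so the grating is almost invisible to first order. To second order, it acts on the ray with velocity $v=(1,\theta)$ like the coefficient
$$\frac{[\alpha,\beta]}{2N\,d\phi(v)}.$$
As $d\phi$ approaches the light cone, these coefficients span all functions of $\theta$. The cost of reaching a given angular frequency is only polynomial in that frequency. We can therefore cancel an arbitrary direction-dependent error with gratings. Iterating, we obtain an exact solution, and the polynomial cost makes it smooth.

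Several ingredients come from elsewhere. The generation of Lie brackets by fast oscillations is classical in control theory [KJ88], and travelling modulations of a medium are studied in optics [HSGP21]. The iteration is modelled on that of Nash [Nas54], with an inner loop in the spirit of Källén [Käl78]. Giving different oscillations disjoint supports in time is a device from convex integration for fluids [CL22, GR24]. That timelike singularities are invisible to light rays is well known [LOSU20]. The closest non-uniqueness results we know are Boman's example for a weighted Radon transform [Bom93], Novikov's transparent connections on the plane, which do not have compact support [Nov02], and the flexibility of Finsler lens maps [BI16].

### 1.4. Plan of the paper

In Section 2 we reduce both problems to a common normal form statement, Theorem 2.2. Section 3 computes the effect of a grating and shows how to superpose gratings. We carry out the iteration in Section 4 and deduce the results above in Section 5.

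## 2. Gauge transformations that depend on direction

### 2.1. Generalised connections

Let $\mathcal N\subset TM$ be the bundle of future null vectors, let $S=\mathcal N/\mathbb R_+$, and let $X$ be the geodesic vector field. A *generalised connection* is a smooth map $B:\mathcal N\to\mathfrak g$ that is positively homogeneous of degree one. Equation (1.1) defines its parallel transport along future null geodesics. A smooth map $u:S\to G$ acts on the right by
$$B\triangleleft u=u^{-1}Xu+u^{-1}Bu,$$
and
$$P^{B\triangleleft u}_\gamma=u(\dot\gamma(\tau))^{-1}\,P^B_\gamma\,u(\dot\gamma(0)). \tag{2.1}$$
Supports are always understood after projection to $M$. The support of a gauge transformation is the closure of the set over which it differs from the identity.

**Theorem 2.1.** *Let $V\subset M$ be open, let $A$ be a connection, and let $E$ be a generalised connection with compact support in $V$. There are a connection $a$ and a map $u:S\to G$, both smooth and compactly supported in $V$, such that $(A+E)\triangleleft u=A+a$.*

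### 2.2. Two local problems

Let $g$ be as in (1.2) and write $x=(t,x')$. Choose a smooth $h_t$-orthonormal frame $e_1,\dots,e_d$. We treat two cases in parallel. In both, the objects are functions of $(x,\theta)\in\mathbb R^{1+d}\times\mathbb S^{d-1}$.

**Case I (connections).** Functions are $\mathfrak g$-valued, and $[\cdot,\cdot]$ is the pointwise bracket. We identify a generalised connection with its values on the vectors $\partial_t+\theta^ie_i$. Let $D$ be the vector field whose integral curves are the null geodesics parametrised by $t$. Then
$$H\triangleleft u=u^{-1}Du+u^{-1}Hu.$$
We write $f^u=u^{-1}fu$, and $e^w$ is the pointwise exponential.

**Case II (metrics).** Functions are real-valued. We identify $f(x,\theta)$ with the time-dependent Hamiltonian $f(x,\theta)|\xi|$ on $T^*\mathbb R^d\setminus0$, where $|\xi|=|\xi|_{h_t}$ and $\theta_i=\xi(e_i)/|\xi|$. A positive function $c(x)$ thus generates the null geodesics of $-dt^2+c^{-2}h_t$. We let $D=\partial_t$ at fixed $(x',\xi)$, and
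$$[f,w]=X_fw=\partial_\xi f\cdot\partial_{x'}w-\partial_{x'}f\cdot\partial_\xi w .$$
A gauge transformation is a smooth family $u=(u_t)$ of homogeneous symplectomorphisms. We let $H\triangleleft u$ be the homogeneous Hamiltonian whose trajectories are the curves $u_t^{-1}(z(t))$, where $z(t)$ is a trajectory of $H$. We write $f^u=f\circ u$ for the composition of the Hamiltonian with $u$. Finally, $e^w$ is the time-one map of $-X_w$, taken at each fixed $t$.

Set $D_Hw=Dw+[H,w]$. In both cases, direct differentiation gives
$$(H+f)\triangleleft u=H\triangleleft u+f^u,\qquad
\partial_\sigma f^{e^{\sigma w}}=[f,w]^{e^{\sigma w}},\qquad
\partial_\sigma(H\triangleleft e^{\sigma w})=(D_Hw)^{e^{\sigma w}}. \tag{2.2}$$
With $Tf=[f,w]$, Taylor's formula then reads
$$H\triangleleft e^w=H+\sum_{j=0}^{q-1}\frac{T^jD_Hw}{(j+1)!}+\int_0^1\frac{(1-\sigma)^q}{q!}\,(T^qD_Hw)^{e^{\sigma w}}\,d\sigma. \tag{2.3}$$
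Gauge transformations preserve $t$, so those supported in disjoint sets of times act independently.

Fix a bounded open set $V\subset\mathbb R^{1+d}$. In Case I, let $L_0(x,\theta)$ be any smooth function. In Case II, let $L_0=1$. Our main technical result is the following.

**Theorem 2.2.** *Let $K\subset V$ be compact and let $E(x,\theta)$ be smooth and supported in $K$. In Case II, assume that $E$ is sufficiently small in $C^\infty$. Then there are a smooth function $\Phi(x)$, independent of $\theta$, and a smooth gauge transformation $u$, both compactly supported in $V$, such that*
$$(L_0+E)\triangleleft u=L_0+\Phi .$$
*In both cases, for each $k$, we can make $\|\Phi\|_{C^k}$ as small as we wish if $E$ is small enough in $C^\infty$.*

We take norms over $\overline V\times\mathbb S^{d-1}$ and write $\|f\|_{r,\lambda}=\max_{j\le r}\lambda^{-j}\|f\|_{C^j}$ for $\lambda\geq1$.

**Lemma 2.3.** *Let $w$ be supported in $V$. Suppose that $\|w\|_{r+1,\lambda}\le C_0$ in Case I, and $\|w\|_{r+1,\lambda}\le C_0\lambda^{-2}$ in Case II. Then, for $|\sigma|\le1$,*
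$$\|f^{e^{\sigma w}}\|_{r,\lambda}\le C\|f\|_{r,\lambda},\qquad
\|H\triangleleft e^w\|_{r,\lambda}\le C\big(\|H\|_{r,\lambda}+\lambda\|w\|_{r+1,\lambda}\big),$$
*with $C$ independent of $\lambda$.*

*Proof.* In Case I, the first estimate follows from the Leibniz and chain rules. In Case II, the vector field induced by $X_w$ on the cosphere bundle has derivatives of order $j\le r$ bounded by $C\lambda^{j-1}$. So does the rate of change of $\log|\xi|$. After lengths are rescaled by $\lambda$, the flow is therefore bounded in $C^r$, which gives the first estimate. The second follows from
$$H\triangleleft e^w=H^{e^w}+\int_0^1(Dw)^{e^{\sigma w}}d\sigma. \qquad\square$$

## 3. Gratings

### 3.1. Scales and symbols

Fix an integer $s\ge1$ and let $\mu$ be large. Set
$$\delta=\mu^{-6d-22},\qquad \Lambda=\mu\,\delta^{-2d},\qquad N_1=\Lambda^8,\qquad N=\Lambda^{20}=\mu^\kappa. \tag{3.1}$$
The particular values are unimportant. What matters is that $\kappa$ depends only on $d$, and not on $s$.

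We use two more parameters. The angular frequency $\nu$ lies in $[\mu^2,\mu^3]$. The size $\varepsilon>0$ satisfies
$$\varepsilon\le\mu\ \text{ in Case I},\qquad \varepsilon\le N^{-4}\ \text{ in Case II}. \tag{3.2}$$
In this section and in Section 4.1, constants may depend on $s$, on the number of derivatives taken, and on $g,G,V,L_0$. They never depend on $\mu$, $\nu$ or $\varepsilon$. We write $f\equiv f'$ if $\sup|f-f'|\le CN^{-s-1}$. Lemma 2.3, with $r=0$ and $\lambda=N$, will apply to each factor $e^w$ that we construct. Hence our gauge transformations preserve the relation $\equiv$.

We work over a background $L=L_0+\Psi(x)$ such that
$$|\partial^j\Psi|\le C_j\mu^{1+2j}\ \text{ for all } j\geq 0,\qquad\text{and}\qquad |\Psi|\le\tfrac34\ \text{ in Case II}. \tag{3.3}$$
Put $c=1$ in Case I and $c=1+\Psi$ in Case II.

A *symbol* is a smooth function $f(x,\theta,y,z)$ that is $2\pi$-periodic in $y$ and $z$. We write $f=O_\nu(b)$ if all its derivatives satisfy
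$$|\partial_{x,y}^i\,\partial_\theta^j\,\partial_z^l f|\le C_{ijl}\,b\,\Lambda^i\nu^j .$$
Means in the periodic variables are denoted by $\langle\cdot\rangle_y$ and $\langle\cdot\rangle_z$. We let $\partial_y^{-1}f$ be the mean-zero primitive of $f-\langle f\rangle_y$, and define $\partial_z^{-1}$ in the same way.

Given a bounded constant covector $\zeta\in\mathbb R^d$, we regard a symbol as a function of $(x,\theta)$ by substituting
$$y=N_1t,\qquad z=N(t-\zeta\cdot x').$$
If $f=O_\nu(b)$, this function satisfies $\|f\|_{r,N}\le Cb$ for every $r$. Define
$$p_i(x)=c(x)\,\zeta\cdot e_i(x),\qquad m=1-p\cdot\theta .$$
A superscript $0$ will indicate that $y$ and $z$ are held fixed. The chain rule gives
$$D_Lf=Nm\,\partial_zf+N_1\partial_yf+D_L^0f. \tag{3.4}$$
In Case I the bracket is pointwise. In Case II,
$$[f,w]=[f,w]^0+N\big(\partial_zf\;\zeta\cdot\partial_\xi w-\zeta\cdot\partial_\xi f\;\partial_zw\big). \tag{3.5}$$
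If $f=O_\nu(b)$ and $w=O_\nu(b')$, then in both cases
$$D^0_Lf=O_\nu(\Lambda^3b),\qquad [f,w]^0=O_\nu(\Lambda^2bb'). \tag{3.6}$$

### 3.2. The effect of one grating

For $|p|<1$, define
$$\mathsf K(p,\theta)=\frac1m\quad\text{in Case I},\qquad
\mathsf K(p,\theta)=\frac4m-3-\frac{1-|p|^2}{m^2}\quad\text{in Case II}.$$
Set $\alpha_0=\Lambda\sqrt{N\varepsilon}$ in Case I and $\alpha_0=\Lambda\sqrt\varepsilon$ in Case II.

**Lemma 3.1.** *Let $\alpha(x,y)$ and $\beta(x,y)$ be $O_\nu(\alpha_0)$, with $\beta=0$ in Case II. Suppose that $|p|\le1-C^{-1}\nu^{-2}$ on their supports, and let $a=\alpha\cos z+\beta\sin z$. Then there are a symbol $F(x,\theta,y)$ and a product $v$ of boundedly many factors $e^w$, with $w=O_\nu(\sqrt\varepsilon/\mu)$, such that*
$$(L+a)\triangleleft v\equiv L+F$$
*and*
$$F=\frac{[\alpha,\beta]}{2N}\,\mathsf K(p,\theta)+O_\nu(\varepsilon/\mu)\ \ \text{in Case I},\qquad
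F=\frac{\alpha^2}{4c}\,\mathsf K(p,\theta)+O_\nu(\varepsilon/\mu)\ \ \text{in Case II}.$$
*The symbols $F$ and $w$ are supported in $\operatorname{supp}\alpha\cup\operatorname{supp}\beta$.*

*Proof.* On these supports we have $m\ge C^{-1}\nu^{-2}$ and
$$|\nabla_\theta m|^2=|p|^2-(p\cdot\theta)^2\le2m.$$
Together with (3.3), this gives $|\partial_x^i\partial_\theta^jm|\le Cm\Lambda^i\nu^j$. Hence $1/m=O_\nu(\nu^2)$.

Let $\mathcal I=(Nm)^{-1}\partial_z^{-1}$, let $D'=N_1\partial_y+D_L^0$, and let $\eta=\Lambda^{-8}$. If $f=O_\nu(b)$ and $f'=O_\nu(b')$, then (3.5) and (3.6) give
$$D'\mathcal If=O_\nu(\eta b),\qquad [f',\mathcal If]=O_\nu(\varpi bb'),$$
where $\varpi=\nu^2/N$ in Case I and $\varpi=\nu^3$ in Case II. By (3.1) and (3.2), both cases satisfy
$$\varpi\alpha_0\le\eta,\qquad \varpi\alpha_0^2\le\varepsilon\Lambda^3 .$$

We remove the dependence on $z$ in steps. Suppose that $H_k=L+F_k+Z_k$, where $F_k=O_\nu(\alpha_0)$ is independent of $z$, and $Z_k=O_\nu(\alpha_0\eta^k)$ has zero mean in $z$. We start from $F_0=0$ and $Z_0=a$. Put $w_k=-\mathcal IZ_k$, which is $O_\nu(\alpha_0\nu^2/N)$ and hence $O_\nu(\sqrt\varepsilon/\mu)$. By (3.4),
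$$D_{H_k}w_k=-Z_k+D'w_k+[F_k+Z_k,w_k].$$
Each further bracket with $w_k$ gains a factor $\varpi\alpha_0\eta^k\le\eta$. We can therefore truncate (2.3) after boundedly many terms, and we obtain
$$H_k\triangleleft e^{w_k}\equiv L+F_k+D'w_k+[F_k,w_k]+\tfrac12[Z_k,w_k]+O_\nu(\varpi\alpha_0^2\eta^{2k+1}).$$
Write the right side as $L+F_{k+1}+Z_{k+1}$ by separating the mean in $z$. The term $D'w_k$ has zero mean. Thus
$$Z_{k+1}=O_\nu(\alpha_0\eta^{k+1}),\qquad F_{k+1}-F_k=O_\nu(\varpi\alpha_0^2\eta^k).$$
After boundedly many steps we have $Z_k\equiv0$, and we set $F=F_k$. Since $\varpi\alpha_0^2\eta\le\varepsilon/\mu$,
$$F=\tfrac12\langle[a,w_0]\rangle_z+O_\nu(\varepsilon/\mu).$$

It remains to compute this mean. In Case I,
$$w_0=-\frac{\alpha\sin z-\beta\cos z}{Nm},\qquad\text{so}\qquad \langle[a,w_0]\rangle_z=\frac{[\alpha,\beta]}{Nm}.$$
In Case II, the Hamiltonians are $a=\alpha|\xi|\cos z$ and $w_0=-\alpha|\xi|\sin z/(Nm)$. The term $[a,w_0]^0$ is $O_\nu(\varepsilon/\mu)$. The other term in (3.5) has mean
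$$\frac{\alpha^2}2\,\zeta\cdot\partial_\xi\frac{|\xi|^2}{m}
=\frac{\alpha^2|\xi|}{2c}\Big(\frac{2\,p\cdot\theta}{m}+\frac{|p|^2-(p\cdot\theta)^2}{m^2}\Big)
=\frac{\alpha^2|\xi|}{2c}\,\mathsf K(p,\theta). \qquad\square$$

### 3.3. Inverting the kernel on the sphere

Let $\rho=1-c_0\nu^{-2}$, where $c_0\in(0,1)$ is a small constant depending on $d$. The operator
$$b\mapsto\int_{\mathbb S^{d-1}}\mathsf K(\rho\omega,\theta)\,b(\omega)\,d\omega$$
commutes with rotations. It acts on spherical harmonics of degree $\ell$ by a scalar $\lambda_\ell$.

**Lemma 3.2.** *In both cases, $|\lambda_0|\le C\nu^2$, and $\lambda_\ell\ge C^{-1}\nu^{-d}$ for $1\le\ell\le\nu$.*

*Proof.* The first bound holds because $|\mathsf K|\le C\nu^2$. For the second, regard the kernel as a function of $\sigma=\omega\cdot\theta$, and put $q=\ell+\frac{d-3}2$. The Funk–Hecke and Rodrigues formulas [AH12, Chapter 2] give
$$\lambda_\ell=\frac{C_d}{2^\ell\,\Gamma(\ell+\frac{d-1}2)}\int_{-1}^1\mathsf K^{(\ell)}(\sigma)\,(1-\sigma^2)^q\,d\sigma,\qquad C_d>0 .$$
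Let $I_j=\int_{-1}^1(1-\sigma^2)^q(1-\rho\sigma)^{-j}d\sigma$.

In Case I,
$$\lambda_\ell=\frac{C_d\,\ell!}{\Gamma(\ell+\frac{d-1}2)}\Big(\frac\rho2\Big)^\ell I_{\ell+1}. \tag{3.7}$$
On the interval $\frac1{2\nu}\le1-\sigma\le\frac1\nu$ we have
$$\frac{\rho(1-\sigma^2)}{2(1-\rho\sigma)}\ge1-\frac4\nu .$$
The $\ell$-th power of this quotient is bounded below for $\ell\le\nu$. Restricting the integral to this interval gives $(\rho/2)^\ell I_{\ell+1}\ge C^{-1}\nu^{-(d-3)/2}$. The claim follows from (3.7) and Stirling's formula.

In Case II, formula (3.7) holds with $I_{\ell+1}$ replaced by $4I_{\ell+1}-(\ell+1)(1-\rho^2)I_{\ell+2}$. It therefore suffices to show that
$$(\ell+1)(1-\rho^2)\,I_{\ell+2}/I_{\ell+1}\le3. \tag{3.8}$$
Substitute $\sigma=(\rho-\sigma')/(1-\rho\sigma')$ and then $r=1-\sigma'$. The quotient $(1-\rho^2)I_{\ell+2}/I_{\ell+1}$ becomes the mean of $1-\rho+\rho r$ for the probability density on $[0,2]$ proportional to
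$$(2-r)^q\,W(r),\qquad W(r)=r^q(1-\rho+\rho r)^{-(\ell+d-2)} .$$
Since $\ell+d-2-q\ge\frac12$, the function $W$ is decreasing for $r\ge r_0:=2q(1-\rho)/\rho$. The mean of $r$ is therefore at most its mean for the density proportional to $(2-r)^q$ on $[r_0,2]$. This is at most $r_0+2/(q+2)$. As $q+2\ge\ell+1$ and $\ell\le\nu$, the left side of (3.8) is at most $2+Cc_0$. We fix $c_0$ so that $Cc_0\le1$. $\square$

### 3.4. Superposition

Set $J=\kappa(s+1)+1$. The next lemma realises any function of $(x,\theta)$ as a time average of gratings. It gains a full power of $\mu$, while the angular frequency increases only by $\mu^{1/J}$.

**Lemma 3.3.** *Let $\nu'\geq\mu^2$ and $\nu=\nu'\mu^{1/J}\le\mu^3$. Let $f(x,\theta)=O_{\nu'}(\varepsilon)$ be supported in $V$, and let $Y\subset\mathbb R/2\pi\mathbb Z$ be an open arc of length $2\pi/J$. Then there are a function $a(x)$, a symbol $F(x,\theta,y)=O_\nu(\varepsilon\Lambda^2)$, and a product $v$ of boundedly many factors $e^w$, such that*
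$$(L+a)\triangleleft v\equiv L+F,\qquad \langle F\rangle_y=f+O_\nu(\varepsilon/\mu).$$
*They are supported within distance $2\delta$ of $\operatorname{supp}f$, at times with $N_1t\in Y$. For every $r$,*
$$\|a\|_{r,N}\le C\sqrt\varepsilon\,\Lambda^{11},\qquad \|w\|_{r,N}\le C\sqrt\varepsilon/\mu .$$

*Proof.* Expand $f=\sum_\ell f_\ell$ in spherical harmonics. For every $q$,
$$\|\partial_x^if_\ell\|_{L^2(\mathbb S^{d-1})}\le C\varepsilon\Lambda^i(\nu'/\ell)^q,\qquad \ell\geq1.$$
Since $\nu'/\nu=\mu^{-1/J}$, Sobolev embedding with $q$ large shows that $\sum_{\ell>\nu}f_\ell=O_\nu(\varepsilon/\mu)$. Put
$$b(x,\omega)=b_0+\sum_{1\le\ell\le\nu}\lambda_\ell^{-1}f_\ell(x,\omega),$$
where $b_0$ is a constant. By Lemma 3.2, the sum has $L^2$ norm at most $C\varepsilon\nu^d$. Its degree is at most $\nu$, so it is bounded by $C\varepsilon\nu^{2d}$. The same argument applies to its derivatives in $x$.

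In Case I, take $b_0=0$. In Case II, take for $b_0$ a large multiple of $\varepsilon\nu^{2d}$, so that $b_0/2\le b\le2b_0$. In both cases $|\partial_x^ib|\le C\varepsilon\nu^{2d}\Lambda^i$, and
$$f=f_0-\lambda_0b_0+\int\mathsf K(\rho\omega,\theta)\,b(x,\omega)\,d\omega+O_\nu(\varepsilon/\mu). \tag{3.9}$$

We now discretise. Cover $\operatorname{supp}f$ by balls of radius $\delta$ with centres $x_j$ and bounded overlap. Choose cutoffs $\chi_j$ supported in these balls, with $|\partial^i\chi_j|\le C\delta^{-i}$ and $\sum\chi_j^2=1$ on $\operatorname{supp}f$. Partition $\mathbb S^{d-1}$ into $O(\delta^{1-d})$ cells $\Sigma_k$ of positive measure and diameter at most $\delta$. Pick $\omega_k\in\Sigma_k$, and put $b_k(x)=\int_{\Sigma_k}b\,d\omega$.

For each pair $(j,k)$, choose $\zeta$ so that the associated function $p=p_{jk}$ satisfies $p_{jk}(x_j)=\rho\omega_k$. For $\omega\in\Sigma_k$, (3.3) shows that $p_{jk}-\rho\omega=O_\nu(\delta\mu^3)$ on $\operatorname{supp}\chi_j$. In particular, $|p_{jk}|\le1-\frac12c_0\nu^{-2}$ there. Along the segment from $p_{jk}$ to $\rho\omega$, the bound on $1/m$ from Lemma 3.1 gives $\partial_p\mathsf K=O_\nu(\nu^6)$. Hence
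$$\mathsf K(p_{jk},\theta)-\mathsf K(\rho\omega,\theta)=O_\nu(\delta\mu^3\nu^6).$$
Our choice of $\delta$ gives $\delta\mu^3\nu^{2d+6}\le\mu^{-1}$. Multiplying (3.9) by $\sum\chi_j^2$, we obtain
$$f=f_*(x)+\sum_{j,k}\chi_j^2\,b_k\,\mathsf K(p_{jk},\theta)+O_\nu(\varepsilon/\mu), \tag{3.10}$$
where $f_*=(f_0-\lambda_0b_0)\sum\chi_j^2=O_\nu(\varepsilon\nu^{2d+2})$.

In Case I we split the terms once more. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, there is a basis of $\mathfrak g$ consisting of brackets $[\mathsf e_l,\mathsf e_l']$. We write $b_k=\sum_lb_{kl}[\mathsf e_l,\mathsf e'_l]$.

There are now at most $C\delta^{-2d}=C\Lambda/\mu$ terms in (3.10). We can therefore assign to each its own bump $\psi(y)$, a translate of $\psi_0(\Lambda y)$ for a fixed real $\psi_0\in C_c^\infty(\mathbb R)$, so that the bumps have disjoint supports in $Y$. The number $\vartheta=\langle\psi^2\rangle_y$ is comparable to $\Lambda^{-1}$.

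In Case I, the term with indices $(j,k,l)$ is assigned the grating with
$$\alpha=\alpha_0\,\psi\chi_j\,\mathsf e_l,\qquad \beta=\frac{2Nb_{kl}}{\alpha_0\vartheta}\,\psi\chi_j\,\mathsf e'_l .$$
In Case II, the term with indices $(j,k)$ is assigned the grating with
$$\alpha=\psi\chi_j\sqrt{4cb_k/\vartheta}.$$
These amplitudes are $O_\nu(\alpha_0)$. For the square root, we use that $b_k$ is comparable to $b_0|\Sigma_k|$ and that $|\partial^i_xb_k|\le Cb_0|\Sigma_k|\Lambda^i$.

By Lemma 3.1, each grating is equivalent, modulo $\equiv$, to $\psi^2/\vartheta$ times the corresponding term of (3.10), plus $O_\nu(\varepsilon/\mu)$. To the term $f_*$ we assign $\psi^2f_*/\vartheta$, which is already independent of $\theta$ and needs no gauge transformation.

Let $a$ be the sum of all these functions, and let $F$ be the sum of the resulting symbols. The summands have disjoint supports in time, so neither the estimates nor the errors accumulate. For the same reason, we can add the generators $w$ with the same position in the different products. This gives a single product $v$ of bounded length. The formula for $\langle F\rangle_y$ is (3.10). $\square$

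## 4. The iteration

### 4.1. One step

The following proposition reduces the error to an arbitrary power of the new frequency $N=\mu^\kappa$. For functions $\Phi(x)$ and $E(x,\theta)$, write
$$\mathcal Q(r,\mu)=\|\Phi\|_{r,\mu}+\|E\|_{r,\mu}.$$

**Proposition 4.1.** *For every $s\ge1$ there are $R(s)$, $\mu_*(s)$ and constants $C(r,s)$ with the following property. Let $\mu\ge\mu_*(s)$. Let $\Phi(x)$ and $E(x,\theta)$ be smooth and supported in $V$, at distance more than $\mu^{-1}$ from $\partial V$. Put $\varepsilon=\sup|E|$, and suppose that $\mathcal Q(R(s),\mu)\le\mu$. In Case II, suppose also that $\sup|\Phi|\le\frac12$ and $\varepsilon\le N^{-4}$.*

*Then there are $a(x)$, $E'(x,\theta)$ and a finite product $u=\prod e^{w_i}$, all supported within distance $\mu^{-1}$ of $\operatorname{supp}E$, such that*
$$(L_0+\Phi+E)\triangleleft u=L_0+\Phi+a+E',\qquad \sup|E'|\le N^{-s}.$$
*For every $r$,*
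$$\|a\|_{r,N}+N\sum_i\|w_i\|_{r,N}\le C(r,s)\sqrt\varepsilon\,N/\mu, \tag{4.1}$$
$$\|\Phi+a\|_{r,N}+\|E'\|_{r,N}\le C(r,s)\big(1+\mathcal Q(r,\mu)+\sqrt\varepsilon\,N/\mu\big). \tag{4.2}$$

*Proof.* We may assume $\varepsilon>0$. The hypotheses imply (3.2). Take $R=J$. Mollify $\Phi$ and $E$ at the scale $\mu^{-2}$, using compactly supported kernels whose moments of orders $1$ to $R$ vanish. On the sphere, do this in charts. Call the results $\Psi$ and $\tilde E$. Then
$$|\Phi-\Psi|+|E-\tilde E|\le C\mu^{-2R}\mu^{R+1}=CN^{-s-1}.$$
Moreover, $\Psi$ satisfies (3.3) and $\tilde E=O_{\mu^2}(\varepsilon)$. Put $L=L_0+\Psi$.

For $0\le l\le J$, let $\nu_l=\mu^{2+l/J}$ and $\varepsilon_l=\varepsilon\mu^{-l}$. Choose disjoint open arcs $Y_0,\dots,Y_{J-1}$ of length $2\pi/J$. We construct gauge transformations $u_l$, and symbols $F_l$ and $Z_l$ independent of $z$, such that
$$(L+\tilde E)\triangleleft u_l\equiv H_l:=L+F_0+\dots+F_{l-1}+Z_l,\qquad Z_l=O_{\nu_l}(\varepsilon_l). \tag{4.3}$$
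We start with $u_0=\mathrm{id}$ and $Z_0=\tilde E$.

Given (4.3), apply Lemma 3.3 to $f=\langle Z_l\rangle_y$, with the arc $Y_l$ and the parameters $\nu_l,\nu_{l+1},\varepsilon_l$. It gives $a_l$, $v_l$ and $F_l=O_{\nu_{l+1}}(\varepsilon_l\Lambda^2)$. Set
$$w=N_1^{-1}\partial_y^{-1}(F_l-Z_l)=O_{\nu_{l+1}}(\varepsilon_l\Lambda^{-6}).$$
The mean of $F_l-Z_l$ is $O_{\nu_{l+1}}(\varepsilon_l/\mu)$, and $H_l=O_{\nu_l}(\Lambda^3)$. Hence (3.4) and (3.6) give
$$D_{H_l}w=F_l-Z_l+O_{\nu_{l+1}}(\varepsilon_l/\mu).$$
None of these symbols depends on $z$, so each further bracket with $w$ gains a factor $\varepsilon_l\Lambda^{-4}\le\mu\Lambda^{-4}$. Truncating (2.3), we obtain
$$H_l\triangleleft e^w\equiv L+F_0+\dots+F_l+O_{\nu_{l+1}}(\varepsilon_l/\mu).$$
This is (4.3) for $l+1$, with $u_{l+1}=u_le^w$.

At the end, $Z_J\equiv0$ because $\varepsilon_J\le N^{-s-1}$. Let $a=\sum a_l$ and $v=v_0\cdots v_{J-1}$. The arcs are disjoint, so
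$$(L+a)\triangleleft v\equiv L+F_0+\dots+F_{J-1}.$$
With $u=u_Jv^{-1}$ we get $(L+\tilde E)\triangleleft u\equiv L+a$. Undoing the mollification gives
$$E':=(L_0+\Phi+E)\triangleleft u-L_0-\Phi-a\equiv0 .$$
Thus $\sup|E'|\le N^{-s}$ when $\mu$ is large.

The supports have grown by at most $C\mu^{-2}+2J\delta\le\mu^{-1}$. The number of factors in $u$ is bounded in terms of $s$, and (4.1) follows from the bounds above. Finally, (4.2) follows from (4.1), the definition of $E'$, and Lemma 2.3 with $\lambda=N$. In Case II that lemma applies because $\sqrt\varepsilon\le N^{-2}$. $\square$

### 4.2. Proof of Theorem 2.2

Enlarge $\mu_*(s)$ so that
$$C(r,s)\le\mu^{1/4}\qquad\text{for } \mu\geq\mu_*(s) \text{ and } r\le\max\{R(s),s\}. \tag{4.4}$$
Fix $k\geq0$ and put $s_0=2\kappa(k+2)$. Choose $\mu_0\geq\mu_*(s_0)$ large, and let $\mu_{j+1}=\mu_j^\kappa$. We require that $\|E\|_{C^{R(s_0)}}\le\mu_0$, and that $\sum\mu_j^{-1}$ is less than both $\frac12$ and $\operatorname{dist}(K,\partial V)$. In Case II, and for the last assertion of the theorem, we fix $\mu_0$ first and then assume that
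$$\|E\|_{C^{R(s_0)}}\le\mu_0^{-s_0}. \tag{4.5}$$

Start with $\Phi_0=0$ and $E_0=E$. At stage $j$, we apply Proposition 4.1 with $\mu=\mu_j$ and some integer $s=s_j\geq s_0$. It gives $a_j$, generators $w_{ji}$, and
$$\Phi_{j+1}=\Phi_j+a_j,\qquad E_{j+1}=E_j'.$$
Write $\varepsilon_j=\sup|E_j|$ and $\mathcal Q_j(r)=\|\Phi_j\|_{r,\mu_j}+\|E_j\|_{r,\mu_j}$. Say that stage $j$ is *ready for $s$* if $\mu_j\ge\mu_*(s)$ and $\mathcal Q_j(R(s))\le\mu_j$. Stage $0$ is ready for $s_0$.

Suppose that stage $j$ is ready for $s_j$. By (4.2) and (4.4),
$$\mathcal Q_{j+1}(R(s_j))\le\mu_j^{1/4}\big(1+\mu_j+\mu_{j+1}\mu_j^{-1/2}\big)\le\mu_{j+1}.$$
So stage $j+1$ is again ready for $s_j$. We let $s_{j+1}=s_j+1$ if stage $j+1$ is ready for that value, and $s_{j+1}=s_j$ otherwise. By the proposition and (4.1),
$$\varepsilon_{j+1}\le\mu_{j+1}^{-s_j},\qquad
\|a_j\|_{C^r}+\sum_i\|w_{ji}\|_{C^r}\le\mu_j^{\kappa(r+1)}\sqrt{\varepsilon_j}\quad\text{for } r\le s_j. \tag{4.6}$$

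Under (4.5), these bounds give $\varepsilon_j\le\mu_j^{-s_0}\le\mu_{j+1}^{-4}$ and $\|a_j\|_{C^k}\le\mu_j^{-1}$ for all $j$. The additional hypotheses in Case II therefore hold at every stage, and
$$\|\Phi_j\|_{C^k}\le\sum_i\mu_i^{-1}. \tag{4.7}$$
The iteration thus continues indefinitely in both cases.

We claim that $s_j\to\infty$. Otherwise $s_j=s$ for all large $j$. For those $j$, estimates (4.2) and (4.6) give
$$\mathcal Q_{j+1}(r)\le C(r,s)\big(2+\mathcal Q_j(r)\big)\qquad\text{for every } r.$$
Hence $\mathcal Q_j(R(s+1))$ grows at most exponentially in $j$, whereas $\mu_j$ grows doubly exponentially. Some later stage is then ready for $s+1$, which is a contradiction.

It follows from (4.6) that
$$\sum_j\|a_j\|_{C^r}+\sum_{j,i}\|w_{ji}\|_{C^r}<\infty\qquad\text{for every } r.$$
So $\Phi_j$ converges in $C^\infty$ to a function $\Phi(x)$. The ordered product of the factors $e^{w_{ji}}$ converges in $C^\infty$, together with its inverse, to a gauge transformation $u$. All supports lie in a fixed compact subset of $V$. Since $\varepsilon_j\to0$, passing to the limit gives $(L_0+E)\triangleleft u=L_0+\Phi$. The last assertion of the theorem follows from (4.7) by taking $\mu_0$ large. $\square$

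## 5. Proofs of the main results

### 5.1. Connections

*Proof of Theorem 2.1.* Use a partition of unity to write $E=E_1+\dots+E_q$, where each $E_j$ is supported in a relatively compact Gaussian normal chart inside $V$. In the first chart, apply Theorem 2.2 to $E_1$, with $L_0=A+E_2+\dots+E_q$. This replaces $E_1$ by the one-form $\Phi_1\,dt$ and leaves the other terms unchanged. Repeat for $E_2,\dots,E_q$ and multiply the gauge transformations. $\square$

*Proof of Theorem 1.1.* Fix a smooth spacelike Cauchy hypersurface. For $0\le\sigma\le1$, let $B_\sigma=(1-\sigma)A_1+\sigma A_0$. Let $U_\sigma:S\to G$ solve $XU_\sigma+B_\sigma U_\sigma=0$, with $U_\sigma=I$ over the hypersurface. Then $u_\sigma=U_0U_\sigma^{-1}$ satisfies $u_0=I$ and $A_1\triangleleft u_\sigma=B_\sigma$.

Choose $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $K$, and set
$$u(x,\theta)=u_{\chi(x)}(x,\theta),\qquad A=A_1+\chi(A_0-A_1).$$
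The generalised connection $E=A_1\triangleleft u-A$ has compact support in $V=\Omega\setminus K$. By Theorem 2.1, there are $a$ and $u'$, compactly supported in $V$, such that
$$A_1\triangleleft uu'=A+a=:A_2.$$
Properties 1 and 2 are clear. Since $uu'$ is supported in $\Omega$, property 3 follows from (2.1). $\square$

*Proof of Corollary 1.2.* Let $K\subset\Omega$ be a closed ball. In the preceding proof, take $A_1=0$ and $A_0=\Phi_0\,dt$, with $\Phi_0\neq0$ supported in $K$. Then $E$ is supported in a fixed compact subset of $\Omega\setminus K$, and it tends to zero in $C^\infty$ with $\Phi_0$. Apply Theorem 2.2 directly, with $L_0=0$. We obtain $A_2=\Phi\,dt$, with $\Phi=\Phi_0$ on $K$ and $\|\Phi\|_{C^k}$ small. The curvature $d\Phi\wedge dt$ is nonzero, because $\Phi$ is nonzero and compactly supported. $\square$

*Proof of Theorem 1.3.* The homotopy $\sigma\mapsto(P^A)^{-1}P^{A+\sigma a}$ proves one inclusion.

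Conversely, let $Q\in\mathcal G_V$. Subdividing a homotopy, we write $Q$ as a finite product of maps $e^f$ with $f\in C_c^\infty(\mathcal R_V;\mathfrak g)$. Choose a real one-form, compactly supported in $V$, whose integral is positive along every ray in the supports of these maps $f$. Divide it by this integral along each such ray. We get a function $\beta$ on $\mathcal N$, homogeneous of degree one and smooth along those rays, with $\int_\gamma\beta=1$.

Let $B$ be a compactly supported generalised connection. Let $U$ solve $XU+BU=0$, with $U=I$ at the past end of every ray. Put
$$B'=B-\beta\,UfU^{-1}.$$
This is a smooth generalised connection, and it differs from $B$ only on a compact subset of $V$. The corresponding solution for $B'$ is $U\exp\big(f\int\beta\big)$, where the integral starts at the past end of the ray. Hence $P^{B'}=P^Be^f$.

Applying this once for each factor, we find $E$ with compact support in $V$ and $P^{A+E}=P^AQ$. Theorem 2.1 and (2.1) now give a connection $a$ with $P^{A+a}=P^AQ$. $\square$

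### 5.2. Metrics

*Proof of Theorem 1.4.* We may assume that $\Omega$ is bounded. As $g_0$ is close to $g$, one sheet of its characteristic set is the graph $\tau=-H_0(x,\xi)$ of a smooth homogeneous Hamiltonian, where $\tau$ is dual to $t$. The trajectories of $H_0$ are the null geodesics of $g_0$, parametrised by $t$. We have $H_0=|\xi|$ outside $K$.

Let $\Theta^\sigma_t$ be the flow of $(1-\sigma)|\xi|+\sigma H_0$ from a fixed initial time, and put $u^\sigma_t=\Theta^0_t(\Theta^\sigma_t)^{-1}$. Then
$$u^0=\mathrm{id},\qquad |\xi|\triangleleft u^1=H_0.$$
For each $t$, the isotopy $\sigma\mapsto u_t^\sigma$ is generated by a homogeneous Hamiltonian. Multiply this Hamiltonian by a fixed $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $K$, and let $u$ be the endpoint of the new isotopy.

If $g_0$ is close enough to $g$, then $u=u^1$ over a fixed neighbourhood of $K$. Therefore
$$|\xi|\triangleleft u=H_0+E,$$
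where $E$ is supported in a fixed compact subset of $V=\Omega\setminus K$. Moreover, $E\to0$ in $C^\infty$ as $g_0\to g$. Since $H_0=|\xi|$ over $V$, Case II of Theorem 2.2 applies. It gives $\Phi$ and $u'$, compactly supported in $V$, with $\Phi$ small in $C^k$ and
$$|\xi|\triangleleft uu'=H_0+\Phi|\xi| .$$
The right side is the Hamiltonian of the smooth metric $g_1$ that equals $g_0$ on $K$ and $-dt^2+(1+\Phi)^{-2}h_t$ outside $K$. The transformation $uu'$ maps its trajectories bijectively to those of $g$, and it is the identity over the complement of $\Omega$. This proves property 3. $\square$

*Proof of Corollary 1.5.* Let $K\subset\Omega$ be a closed ball. Take $g_0=-dt^2+\tilde c^{-2}|dx|^2$, with $\tilde c-1$ small and supported in $K$. Near the centre of $K$, choose $\tilde c$ independent of $t$ and such that $\tilde c^{-2}|dx|^2$ does not have constant curvature. The product of a line with a Riemannian manifold of dimension at least two is conformally flat only if that manifold has constant curvature. Hence $g_0$ is not conformally flat on $K$. The metric given by Theorem 1.4 has the required properties, with $c=\tilde c+\Phi$. $\square$
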